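\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\de}{\delta}
\newcommand{\vt}{\vartheta}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Chaotic ducks: strange attractors\\ of the forced van der Pol equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the van der Pol equation with sinusoidal forcing has strange attractors. Fix any forcing amplitude $b>1$ and any frequency. Then there is a sequence of intervals of the damping parameter, tending to infinity, on which an iterate of the period map is arbitrarily close to the quadratic family. Each interval contains a set of positive measure with a H\'enon-like strange attractor, and also values with infinitely many stable periodic solutions. The equation is not modified, and no numerical computation is used.
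\end{abstract}

\section{Introduction}

Consider the forced van der Pol equation
\begin{equation}\label{vdp}
\ddot x+\mu(x^2-1)\dot x+x=b\cos\omega t,\qquad \mu,b,\omega>0 .
\end{equation}
Cartwright and Littlewood \cite{CL,Li} discovered that it can have infinitely many periodic solutions, and Levinson \cite{Lv} explained this on a simplified model. Haiduc \cite{H} proved that \eqref{vdp} has hyperbolic horseshoes. These chaotic sets do not attract. Chaotic \emph{attractors} of \eqref{vdp} have long been observed numerically \cite{PL}, but to our knowledge their existence has not been proved.

The closest results concern other equations. Levi \cite{Le} found homoclinic tangencies and infinitely many sinks when the damping and the forcing are nearly piecewise constant. Wang and Young \cite{WY} obtained strange attractors for limit cycles driven by short kicks. Guckenheimer, Wechselberger and Young \cite{GWY} gave a mechanism for strange attractors in relaxation oscillators, and illustrated it numerically on a variant of \eqref{vdp}. For \eqref{vdp} with slow forcing, the singular limit of the return map, its turning points and its canards are described in \cite{GHW,B}.

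We settle the question for \eqref{vdp} itself. The idea comes from the theory of canards (or ducks) on the two-torus, due to Guckenheimer and Ilyashenko \cite{GI} and Schurov \cite{S}; see also \cite{SS}. There a trajectory makes many rotations between two visits to the slow curve. As the small parameter decreases, the phase of arrival runs around the circle and passes again and again through an exponentially narrow window of canards. Thus no second parameter is needed. A long relaxation time plays a similar role in \cite{WY}.

In \eqref{vdp} the rotating phase is that of the forcing. Unlike the Poincar\'e map of \cite{S}, our limit map has folds, and a canard stretches a fold to a full parabola. For $b>2$ we use the fold known from \cite{GHW,GWY}. For $1<b\le2$ that fold is absent, and we find another one, at the scale $1/\mu$.

In Section 2 we state the Main Theorem and deduce it from several lemmas. Section 3 treats the slow motion and the jumps, Section 4 the passage near a duck, and Section 5 an auxiliary interval map.

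\section{The forced equation and Poincar\'e map}

\subsection{Preliminary statement of the main result}

Let $\Pi_\mu$ be the map of the $(x,\dot x)$-plane over one period of the forcing.

\begin{definition}
A \emph{strange attractor} is a compact invariant set which is the closure of the unstable manifold of a periodic saddle, whose basin has nonempty interior, and which contains a dense orbit with a positive Lyapunov exponent.
\end{definition}

\begin{theorem}\label{thm-pre}
Fix $b>1$ and $\omega>0$. There is a sequence of disjoint intervals $R_n$, tending to infinity, with the following properties.
\begin{enumerate}
\item For a set of $\mu\in R_n$ of positive Lebesgue measure, $\Pi_\mu$ has a strange attractor.
\item For a residual set of $\mu$ in a subinterval of $R_n$, equation \eqref{vdp} has infinitely many asymptotically stable periodic solutions.
\end{enumerate}
\end{theorem}

These attractors are small and may coexist with sinks. The role of the bound $b>1$ is explained in Remark \ref{rem-small}.

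\subsection{Full statement of the main result}

Put
\[
L=2\pi/\omega,\qquad T=\tfrac32-\ln2,\qquad Q_\alpha(X,Y)=(\alpha+X^2,0).
\]

\begin{theorem}[Main result]\label{thm-main}
Fix $b>1$ and $\omega>0$. There exist numbers $\mu_n=nL/T+O(1)$, nonzero numbers $\varepsilon_n\to0$, positive integers $N_n$, and local coordinates $(X,Y)$ on the plane, depending on $n$ and analytically on $\mu$, such that in these coordinates
\[
\Pi^{N_n}_{\mu_n+\varepsilon_n\alpha}\longrightarrow Q_\alpha\qquad(n\to\infty).
\]
The convergence is uniform, with all derivatives, on compact sets of $(\alpha,X,Y)\in\R^3$.
\end{theorem}

Theorem \ref{thm-pre} follows from this and from a known result.

\begin{theorem}[\cite{MV,V,PT,N,R}]\label{thm-henon}
There are a compact box $\mathcal B\subset\R^3$, an integer $r$, and a neighborhood of $Q$ in $C^r(\mathcal B,\R^2)$, such that every smooth family of embeddings $F_\alpha$ in this neighborhood has the following properties.
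\begin{enumerate}
\item For a set of $\alpha$ of positive measure, $F_\alpha$ has a strange attractor.
\item The family generically unfolds a quadratic homoclinic tangency of a dissipative saddle. Hence $F_\alpha$ has infinitely many sinks for a residual set of $\alpha$ in some interval.
\end{enumerate}
\end{theorem}

Only $\alpha$ near $-2$ matter, and replacing $X$ by $\alpha X$ gives the customary form $(1-|\alpha|X^2,0)$. Assertion 1 is the theorem of Benedicks and Carleson \cite{BC}, as extended by Mora and Viana \cite{MV} and Viana \cite{V}. For the tangency see \cite[Ch.~6]{PT}, and for its consequence see \cite{N,R}.

\subsection{Poincar\'e map}\label{ssec-map}

Put
\[
k(t)=t+\frac b\omega\sin\omega t,\qquad \Phi(x)=\tfrac13(x-1)^2(x+2).
\]
After a shift of time by $L/2$, equation \eqref{vdp} is equivalent to
\begin{equation}\label{sys}
\dot x=w-\mu\Phi(x),\qquad \dot\theta=1-x,\qquad\text{where } w=\theta-k(t).
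\end{equation}
This system is invariant under $(t,\theta)\mapsto(t+L,\theta+L)$. We write
\[
\mu=\frac{\ell_n+a}{T},\qquad \ell_n=(n+\tfrac12)L,\qquad
\de=\sqrt{T/\ell_n},\qquad \gamma=\mu\de^2=1+O(\de^2),
\]
where the \emph{phase} $a$ is bounded. All limits are taken as $n\to\infty$. The letters $c,C$ denote positive constants independent of $n$. In the variable $u=(x-1)/\de$ the system reads
\begin{equation}\label{sysu}
\de\dot u=w-\gamma u^2(1+\de u/3),\qquad \dot\theta=-\de u .
\end{equation}
Differentiating, we get for $P=-\dot u$
\begin{equation}\label{eqP}
\de\dot P=\lambda-AP,\qquad \lambda=k'(t)+\de u,\qquad A=\gamma(2u+\de u^2).
\end{equation}

Let $\Sigma=\{x=0,\ \dot x<0\}$. A point of $\Sigma$ is given by its time $t$ and the value $\vt$ of $\theta$. We use the coordinates $(\sigma,\vt)$, where
\[
\sigma=a+\tfrac12(3t-\vt).
\]
If $x(\cdot)$ is the solution through this point, then $s\mapsto-x(s+\ell_n)$ is again a solution. We call it the \emph{reflected} solution. Its initial data are
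\begin{equation}\label{init}
s_0=t-\ell_n,\qquad x(s_0)=0,\qquad \theta(s_0)=s_0+\tfrac43\mu+t-\vt .
\end{equation}
Define the following maps.
\begin{enumerate}
\item The \emph{drift map} $D_n^\tau(\sigma,\vt,a)$ is the value of $(\theta,u)$ on the reflected solution at time $\tau$.
\item The \emph{jump map} $J_n^\tau(\theta,u,a)=(\hat\sigma,\hat\vt)$ is the first point of $\Sigma$ on the solution with data $(\theta,u)$ at time $\tau$. The time $\hat t$ of this point is the \emph{jump time}.
\item The \emph{half-return map} is $H_n=J_n^\tau\circ D_n^\tau$.
\end{enumerate}
Up to a shift of time by a multiple of $L$, the map $H_n^2$ is the Poincar\'e map of $\Sigma$.

We say that maps \emph{converge near} a real point if, for large $n$, they extend holomorphically to a fixed complex neighborhood of it and converge uniformly there. Then all their derivatives converge too.

\begin{lemma}[Drift Lemma]\label{lem-drift}
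Let $(\sigma_0,\vt_0,a_0)$ be real, and let $k(s)<\sigma_0$ for all $s\le\tau$. Then $D^\tau_n$ converges near this point to $\bigl(\sigma,\sqrt{\sigma-k(\tau)}\bigr)$. For nearby real data, $x>0$ on $(s_0,\tau]$,
\[
P(\tau)\to \frac{k'(\tau)}{2\sqrt{\sigma-k(\tau)}},
\]
and the Jacobian of $D_n^\tau$ in $(\sigma,\vt)$ is $O(e^{-c\mu^2})$.
\end{lemma}

\begin{lemma}[Jump Lemma]\label{lem-jump}
Let $k(\tau)<\theta_0$, and put
\[
t_-=\min\{s>\tau: k(s)=\theta_0\},\qquad t_+=\inf\{s>\tau:k(s)>\theta_0\}.
\]
\begin{enumerate}
\item Let real data at time $\tau$ tend to $(\theta_0,u_0,a_0)$, where $u_0>0$. Then the first zero $\hat t$ of $x$ is transversal, and its limit points lie in $[t_-,t_+]$. Moreover, $\theta\to\theta_0$ uniformly on $[\tau,\hat t\,]$, and $u(s)\to\sqrt{\theta_0-k(s)}$ for $\tau<s<t_-$.
\item Let $k'(t_-)>0$, and let $g$ be the inverse of $k$ near $t_-$. Then $J_n^\tau$ converges near $\bigl(\theta_0,\sqrt{\theta_0-k(\tau)},a_0\bigr)$ to $(f_a(\theta),\theta)$, where
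\[
f_a(\theta)=a+\tfrac12\bigl(3g(\theta)-\theta\bigr).
\]
\end{enumerate}
\end{lemma}

In particular, for large $n$ the map $H_n$ is defined and continuous on any given compact set of real $(\sigma,\vt,a)$, and $\hat\vt=\sigma+o(1)$ there.

\begin{remark}\label{rem-small}
If $b<1$, then $0<k'<2$. So $H_n$ converges near every point to $(f_a(\sigma),\sigma)$, and $f_a$ is a diffeomorphism of the circle $\R/L\mathbb Z$. The usual graph transform then gives an invariant circle which, for large $n$, attracts any given compact part of the cylinder $\Sigma/L\mathbb Z$; compare \cite{SW}. Thus for $b<1$ these relaxation oscillations are not chaotic. We do not treat $b=1$.
\end{remark}

From now on $b>1$. The function $k$ has a local maximum at a point $t_m\in(L/4,L/2)$. Put $\theta_*=k(t_m)$, and let $t_v>t_m$ be the next root of $k=\theta_*$. Then $k<\theta_*$ on $(-\infty,t_v)\setminus\{t_m\}$, and $k'(t_v)>0$. By the two lemmas, the jump time of $H_n$ satisfies
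\begin{equation}\label{dich}
\limsup\hat t<t_m\ \text{ if }\lim\sigma<\theta_*,\qquad
\liminf\hat t>t_v\ \text{ if }\lim\sigma>\theta_* .
\end{equation}

\begin{definition}
A \emph{duck} is a sequence of reflected solutions, with bounded real data $(\sigma_n,\vt_n,a_n)$, whose jump times tend to a point $t_1\in(t_m,t_v)$. Subsequences of $n$ are allowed.
\end{definition}

By \eqref{dich}, $\sigma_n\to\theta_*$ for every duck. In the next two lemmas we fix a duck and put $\tau=t_m/2$. We write a nearby complex solution as $(\theta+\eta,u+\xi)$, and its phase as $a_n+\Delta a$. The symbol $\Delta$ denotes increments relative to the duck.

\begin{lemma}[Distortion Lemma]\label{lem-dist}
There are real $\Lambda=\Lambda_n$ and $\nu=\nu_n$, with $e^{c/\de}\le\Lambda\le e^{C/\de}$ and $|\nu|\le2$, such that $J_n^\tau$ is holomorphic for
\[
\rho:=\max(|\xi(\tau)|,|\eta(\tau)|,|\Delta a|)\le\Lambda^{-3/2},
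\]
and in this domain
\begin{gather*}
\Delta\hat\sigma=\Lambda\Bigl(\xi(\tau)+O\bigl(|\eta(\tau)-A(\tau)\xi(\tau)|+\de\rho\bigr)\Bigr),\\
\Delta\hat\vt-\nu\,\Delta\hat\sigma=O\bigl(\de^{-C}(\rho+\Lambda^2\rho^2)\bigr).
\end{gather*}
\end{lemma}

Put $\varphi(X)=X-1-\ln X$ for $\re X>0$.

\begin{lemma}[Dip Lemma]\label{lem-dip}
Let $\eta(\tau)=\de^2X$, where $X$ ranges over a compact subset of $\{\re X>0\}$, and let $|\xi(\tau)|,|\Delta a|\le C_0\de^2$. For every small $h>0$ there are real $\theta_n^\dagger\to\theta_*$ and $u_n^\dagger\to\sqrt{\theta_*-k(t_m+h)}$ such that at time $t_m+h$
\[
\theta+\eta=\theta_n^\dagger+\de^2\bigl(\varphi(X)+O(h^2)+o(1)\bigr),\qquad
u+\xi=u_n^\dagger+O(\de^2).
\]
The constant in $O(h^2)$ does not depend on $h$. The function $u+\xi$ is uniformly bounded on $[\tau,t_m+h]$.
\end{lemma}

\begin{lemma}[Interval Lemma]\label{lem-int}
Let $K>0$ and $S_\alpha(X)=\alpha+K\varphi(X)$. There are $\alpha_j>0$, even integers $M_j$, and nonzero real $r_j,r_j'\to0$ such that
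\[
\frac1{r_j}\Bigl(S^{M_j}_{\alpha_j+r'_j\alpha}(1+r_jX)-1\Bigr)\to\alpha+X^2
\]
uniformly on compact subsets of $\C^2$. All intermediate iterates lie in the right half-plane.
\end{lemma}

\subsection{Existence of strange attractors}

Here we deduce Theorem \ref{thm-main} from the lemmas.

\subsubsection{Heuristic ideas}

In the limit, $H_n$ acts on $\sigma$ as the circle map $f_a$. By \eqref{dich}, the graph of this map has a vertical segment over $\theta_*$, filled with ducks. As $\mu$ grows, the graph moves upward and goes around the circle. For $b>2$ the map $f_a$ has a critical point, and once per turn its critical value passes through $\theta_*$. We show that the vertical segment then leads back to the critical point.

For $b\le2$ the map $f_a$ is monotone. However, solutions with $\sigma$ slightly above $\theta_*$ make a short \emph{dip} into the region $x<1$ before they return to the stable branch. A longer dip delays the next jump, and this creates the fold $\varphi$.

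\subsubsection{Reduction to the half-return map}

It suffices to prove the convergence in Theorem \ref{thm-main} for an even iterate of $H_n$, taken modulo the shift by $(L,L)$, on a small disc in $\Sigma$. Indeed, the flow carries the disc diffeomorphically into a plane $t=\mathrm{const}$, and conjugates this iterate to an iterate of $\Pi_\mu$. Also, a limit $(c_1\alpha+c_2X^2,0)$ with real $c_1c_2\ne0$ becomes $Q_\alpha$ after a linear rescaling.

\subsubsection{Segments on the line of $\mu$: the case $b>2$}

Let $t_c\in(0,t_m)$ be the root of $k'=3$. Put
\[
\theta_c=k(t_c),\qquad d=\theta_*-\theta_c,\qquad t_1=t_c+\tfrac13(2L-d).
\]

\begin{proposition}
We have $k(s)<\theta_c$ for $s<t_c$, and $t_m<t_1<t_v$.
\end{proposition}

\begin{proof}
Rescaling $t$ and $k$, we may assume that $\omega=1$. Since $b>2$, we have $t_m<L/3$, so $0<d<3(t_m-t_c)<L$. The previous local maximum $\theta_*-L$ of $k$ is therefore below $\theta_c$, which gives the first claim. The same inequalities give $t_1>t_m$. Finally, $b\cos t_c=2$, so
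\[
k(t_c+\tfrac{4\pi}3)=t_c-\tan t_c+\tfrac{4\pi}3-\sqrt3<\tfrac\pi2+\sqrt3<t_m+\sqrt{b^2-1}=\theta_* .
\]
On $(t_m,t_m+L)$ the inequality $k<\theta_*$ holds only to the left of $t_v$. Hence $t_1<t_c+\frac{4\pi}3<t_v$.
\end{proof}

Define $f_a$ by the inverse of $k$ near $t_c$. Then $f_a'(\theta_c)=0$ and $q:=\frac12f_a''(\theta_c)=-k''(t_c)/36>0$. Choose $a_0$ so that $f_{a_0}(\theta_c)=\theta_*$. The definition of $t_1$ means that
\begin{equation}\label{close}
a_0+\tfrac12(3t_1-\theta_*)=\theta_c+L .
\end{equation}
Let $\tau=t_m/2$, $B_n=D_n^\tau\circ H_n$ and $F_n=H_n^2-(L,L)$. By the Drift and Jump Lemmas,
\begin{equation}\label{Blim}
B_n\to\Bigl(f_a(\sigma),\sqrt{f_a(\sigma)-k(\tau)}\Bigr)
\quad\text{near }(\theta_c,\ \theta_*-L,\ a_0).
\end{equation}

\emph{Step 1: the critical curve.} Superscripts will denote components. Since $q\ne0$, the equation $\partial_\sigma B_n^1=0$ has an analytic solution $\sigma=\sigma_n^c(\vt,a)\to\theta_c$. At its real points, the whole differential of $B_n$ in $(\sigma,\vt)$ is small:
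\begin{equation}\label{flat}
dB_n=O(e^{-c\mu^2}).
\end{equation}
Indeed, by the bound on the Jacobian, each of the two drift maps in $B_n$ has differential $v\otimes dD_n^1+O(e^{-c\mu^2})$, where $v=(1,O(1))$ and $dD_n^1\to(1,0)$. The jump map between them has bounded differential. So, up to $O(e^{-c\mu^2})$, the matrix $dB_n$ is a scalar multiple of a bounded matrix whose upper left entry tends to $1$. The upper left entry of $dB_n$ vanishes, and \eqref{flat} follows.

\emph{Step 2: a fixed point on the critical curve.} Take a small $r>0$, and consider the rectangle $|\vt-\theta_*+L|\le2r$, $|a-a_0|\le r$. At the point $(\sigma_n^c(\vt,a),\vt)$, formula \eqref{close} gives
\begin{align*}
F_n^1-\sigma&=\tfrac32(\hat t-t_1)+\tfrac12(a-a_0)+o(1),\\
F_n^2-\vt&=\theta_*-L-\vt+(a-a_0)+o(1),
\end{align*}
where $\hat t$ is the time of the second jump. The second expression has opposite signs on the sides $\vt=\mathrm{const}$. By \eqref{dich}, the first one has the sign of $a-a_0$ whenever $a$ stays away from $a_0$. The Poincar\'e--Miranda theorem yields a common zero $(\vt_n,a_n)$.

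The same formulas show that $a_n\to a_0$, $\vt_n\to\theta_*-L$ and $\hat t\to t_1$. Thus $F_n$ has a fixed point on the critical curve, and the second half of its orbit is a duck.

\emph{Step 3: rescaling.} Take $\Lambda$ and $\nu$ from the Distortion Lemma. Define coordinates centered at the fixed point by
\[
\Delta\sigma=\Lambda^{-1}X,\qquad \Delta\vt-\nu\Delta\sigma=\Lambda^{-3/2}Y,\qquad \Delta a=\Lambda^{-2}\alpha .
\]
Let $(X,Y,\alpha)$ lie in a compact subset of $\C^3$, and put $u_\tau=\sqrt{\theta_*-k(\tau)}$. Since $\Lambda e^{-c\mu^2}\to0$, Taylor's formula with \eqref{Blim} and \eqref{flat} gives the increment of $B_n$:
\[
\eta(\tau)=\frac{\alpha+qX^2+o(1)}{\Lambda^2},\qquad
\xi(\tau)=\frac{\alpha+qX^2+o(1)}{2u_\tau\Lambda^2}.
\]
As $A(\tau)\to2u_\tau$, we have $\eta(\tau)-A(\tau)\xi(\tau)=o(\Lambda^{-2})$. By the Distortion Lemma, $F_n$ takes the form
\[
(X,Y)\mapsto\Bigl(\frac{\alpha+qX^2}{2u_\tau}+o(1),\ O(\de^{-C}\Lambda^{-1/2})\Bigr).
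\]
This proves Theorem \ref{thm-main} for $b>2$. \qed

\subsubsection{Segments on the line of $\mu$: the case $1<b\le2$}

Now define $f_a$ by the inverse of $k$ near $t_v$. We have $k'(t_v)<3$. Indeed, equality would require $b=2$ and $t_v=L$, whereas for $b=2$ one has $\theta_*=(2\pi/3+\sqrt3)/\omega<L=k(L)$. Hence
\[
K:=f_a'(\theta_*)=\frac{3}{2k'(t_v)}-\frac12>0 .
\]
Choose $a_0$ so that $f_{a_0}(\theta_*)=\theta_*$, and fix $t_1\in(t_m,t_v)$.

\emph{Step 1: the map near a duck.} Let $(\sigma_n,\vt_n,a_n)$ be any duck, and put
\[
(\sigma_n^\dagger,\vt_n^\dagger)=H_n(\sigma_n+\de^2,\vt_n,a_n).
\]
We claim that $\sigma_n^\dagger=f_{a_n}(\theta_*)+o(1)$, and that
\begin{multline}\label{dipmap}
H_n(\sigma_n+\de^2X,\ \vt_n+\de^2Y,\ a_n+\de^2\alpha)\\
=(\sigma_n^\dagger,\vt_n^\dagger)+\de^2\bigl(\alpha+K\varphi(X),\ \varphi(X)\bigr)+o(\de^2)
\end{multline}
uniformly on compact subsets of $\{\re X>0\}\times\C^2$.

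By the Drift Lemma, $\eta(\tau)=\de^2(X+o(1))$ and $\xi(\tau)=O(\de^2)$. Apply the Dip Lemma, and then assertion 2 of the Jump Lemma from time $t_m+h$. The limit of that jump map does not depend on $u$ or on $h$. This gives the value of $\sigma_n^\dagger$, and it gives \eqref{dipmap} with error $\de^2(O(h^2)+o(1))$. As $h$ is arbitrary, the claim follows.

\emph{Step 2: choice of the duck.} For small $r$, consider the box
\[
|\sigma-\theta_*|\le r,\qquad |\vt-\theta_*|\le2r,\qquad |a-a_0|\le r,
\]
and the continuous functions
\[
Z_1=\hat t(\sigma,\vt,a)-t_1,\qquad (Z_2,Z_3)=H_n(\sigma+\de^2,\vt,a)-(\sigma,\vt).
\]
Let $n$ be large. By \eqref{dich}, $Z_1$ has opposite signs on the faces $\sigma=\mathrm{const}$. The function $Z_3=\sigma-\vt+o(1)$ has opposite signs on the faces $\vt=\mathrm{const}$.

Any sequence of zeros of $Z_1$ is a duck, so $Z_2=a-a_0+o(1)$ uniformly on $\{Z_1=0\}$. By compactness, for $M=M(n)$ large enough, $Z_2+M(a-a_0)|Z_1|$ has opposite signs on the faces $a=\mathrm{const}$. The Poincar\'e--Miranda theorem gives a common zero of $Z_1,Z_2,Z_3$. This is a duck with $(\sigma_n^\dagger,\vt_n^\dagger)=(\sigma_n,\vt_n)$.

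\emph{Step 3: rescaling.} Use \eqref{dipmap} for this duck, and take $Y-(X-\alpha)/K$ as the second coordinate. In these coordinates $H_n$ converges to $(S_\alpha(X),0)$. So for each fixed $j$, the map $H_n^{M_j}$ converges to $(S_\alpha^{M_j}(X),0)$ on the domain used in the Interval Lemma. Let $j=j(n)$ tend to infinity slowly enough, and rescale $X$ and $\alpha$ as in that lemma. This proves Theorem \ref{thm-main} for $1<b\le2$. \qed

\section{Slow motion and jumps}

Put $m=\mu(x^2-1)$. We use Vitali's theorem in the following form: a bounded sequence of holomorphic maps on a polydisc with real center that converges at the real points converges locally uniformly.

\subsection{Rough estimate in the complex domain}

\begin{proposition}\label{prop-rough}
Let a real solution of \eqref{sys} be defined on a segment $[s_1,\tau]$ of length $l\in[c,C\mu]$. Suppose that on this segment
\[
1<x\le3,\qquad |\dot x|\le Cl,\qquad m\ge\bar m(s):=c\sqrt{\mu(1+\tau-s)} .
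\]
Change $s_1,\tau,a,\theta(s_1)$ by complex numbers of modulus at most $r$, and change $x(s_1)$ by at most $r/\bar m(s_1)$. If $r\le r_0(c,C)$, then the new solution exists along the straight segment between the new endpoints, and the final values of $\theta$ and $u$ change by $O(r)$.
\end{proposition}

\begin{proof}
Parametrize the new segment affinely by $s\in[s_1,\tau]$. The speed of this parametrization is $1+O(r/l)$. The increments $\xi$ of $x$ and $\eta$ of $\theta$ satisfy
\[
\xi'=-m\xi+\eta+O\bigl(r+r|\eta|+rm|\xi|+\mu|\xi|^2\bigr),\qquad
\eta'=-\xi+O(r/l).
\]
Let $N(s)=r+\max_{[s_1,s]}|\eta|$. While $\mu|\xi|/\bar m$ is small, we have $|\xi|'\le-\frac12\bar m|\xi|+CN$. Since $N/\bar m$ increases, this gives $|\xi|\le CN/\bar m$. As $\int ds/\bar m\le C$, Gronwall's inequality yields $N\le Cr$. Then $\mu|\xi|/\bar m\le Cr$, so for small $r$ these estimates hold on the whole segment. At its end, $|\xi|\le Cr\de$.
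\end{proof}

\subsection{Drift: proof of Lemma \ref{lem-drift}}

First let the data be real. Put $\beta=b/\omega$ and $p=\dot x$, so that
\begin{equation}\label{eqp}
\dot p=-mp-x-b\cos\omega s .
\end{equation}

\subsubsection{Fall to the stable branch}

Near $s_0$ we have $\dot x=\frac\mu3(2-x)(x+1)^2+O(1)$. So $x$ reaches $3/2$ at a time $s_1=s_0+O(1/\mu)$, and stays in $[3/2,3]$ until $s_2=s_0+\de$. By \eqref{eqp}, $p(s_2)=O(1/\mu)$. Therefore, by \eqref{init},
\begin{equation}\label{land}
x(s_2)=2+\frac{t-\vt-\beta\sin\omega s_2+O(\de)}{3\mu}.
\end{equation}

\subsubsection{Motion along the stable branch}

Let $2c_0=\inf_{s\le\tau}(\sigma-k(s))>0$. Let $s_3\le\tau$ be maximal such that $w\ge c_0$ on $[s_1,s_3]$. On this segment $1<x\le3$ and $\mu\Phi(x)\ge c_0/2$, because $\dot x$ points inward on the boundary of this region. Hence $m\ge c\sqrt\mu$. From
\[
\frac d{ds}(mp)=-m\,(mp+x+b\cos\omega s)+\frac{2\mu x}{m^2}(mp)^2
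\]
we see that $|mp|$ cannot cross a large constant level upward. So $|p|\le C/m$ on $[s_2,s_3]$, and there $\mu\Phi(x)=w+O(\de)$.

The function $\theta-s$ decreases with speed $x\ge1$, so $w(s)\ge c(1+s_3-s)$. Since $m^2\ge\mu^2\Phi(x)$, we obtain
\begin{equation}\label{mest}
m\ge c\sqrt{\mu(1+s_3-s)},\qquad
\int_{s_2}^{s_3}\Bigl(\frac1{m^2}+\frac\mu{m^3}\Bigr)ds=O(\de).
\end{equation}

Put $\Psi(x)=\frac12(x^2-1)-\ln x$ and
\[
\Theta=s+\mu\Psi(x)+\frac{p+\beta\sin\omega s}{x}.
\]
Then $\dot\Theta=-(p+\beta\sin\omega s)\,p/x^2$. The integral of $p^2/x^2$ is $O(\de)$ by \eqref{mest}. In the other term substitute $p=-(x+b\cos\omega s+\dot p)/m$, and integrate by parts the factors $\sin\omega s$, $\sin\omega s\cos\omega s$ and $\dot p$. For $j=1,2$ we have $1/(mx^j)=O(\de)$, and the derivative of this function is $O(\mu/m^3)$. So the result is again $O(\de)$.

Since $\Psi(2)=T$, $\Psi'(2)=3/2$ and $s_0=t+a-\mu T$, formula \eqref{land} gives
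\[
\Theta(s_3)=\Theta(s_2)+O(\de)=\sigma+O(\de).
\]
Now either $w(s_3)=c_0$, and then $\mu\Phi=O(1)$ at $s_3$, or $s_3=\tau$, and then $\mu\Psi=O(1)$ at $s_3$. In both cases $x(s_3)=1+O(\de)$. As $\Psi-\Phi=O((x-1)^3)$, we get $\theta(s_3)=\Theta(s_3)+O(\de)=\sigma+O(\de)$. Thus $w(s_3)>c_0$, so $s_3=\tau$. This proves the convergence of $D_n^\tau$ at real points.

By \eqref{mest}, $\int_{s_0}^\tau m\,ds\ge c\mu^2$. Liouville's formula now gives the bound on the Jacobian.

\subsubsection{Complex data}

Change $(\sigma,\vt,a)$ by complex numbers of size $r$. Follow the solution for the time $s_1-s_0=O(1/\mu)$ parallel to the real axis. By Gronwall's inequality, $x$ changes by $O(r/\mu)$ and $\theta$ by $O(r)$. Proposition \ref{prop-rough} then applies on $[s_1,\tau]$. So $D_n^\tau$ is holomorphic and bounded in a fixed complex neighborhood, with $\tau$ as one more variable. Vitali's theorem gives the convergence, and differentiation in $\tau$ gives the limit of $P$. \qed

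\subsection{Jump: proof of Lemma \ref{lem-jump}}

\subsubsection{Real solutions}

Consider the segment $[\tau,\min(\hat t,t_++1)]$. While $x\le2$, the function $w$ is bounded there, and then \eqref{sysu} gives $u\le C$. So both bounds hold on the whole segment.

For $x\ge0$ we have $\gamma(1+\de u/3)\ge1/2$. Hence, once $u$ falls below a large negative constant, $\de\dot u\le-u^2/4$. From then on $x$ reaches $0$ in time $O(\de)$, and this contributes $O(\de|\ln\de|)$ to $\int|u|\,ds$. Thus
\begin{equation}\label{intu}
\int|u|\,ds\le C,\qquad \theta=\theta(\tau)+O(\de),\qquad w=\theta_0-k(s)+o(1).
\end{equation}

Where $w\ge c$, the sign of $\dot u$ shows that a positive solution enters any given neighborhood of $\sqrt{\theta_0-k}$ in time $O(\de)$, and stays there. Arbitrarily close to $t_+$ there are segments where $w\le-c$. On them $\de\dot u\le-c-u^2/2$, which forces the jump in time $O(\de)$. At $x=0$ we have $\dot x=w-2\mu/3<0$. This proves assertion 1.

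\subsubsection{Complex solutions}

Put $\lambda_0=k'(t_-)$. Take $\tau_0\in(\tau,t_-)$ close to $t_-$, and put $u_*=\sqrt{\theta_0-k(\tau_0)}$. By Proposition \ref{prop-rough}, assertion 1 and Vitali's theorem, $u(s)\to\sqrt{\theta-k(s)}$ for nearby complex data and complex $s$ near $\tau_0$. So the solution reaches $u=u_*$ at a complex time $s$ near $\tau_0$ that depends holomorphically on the data. At that time $P=k'(s)/(2u_*)+o(1)$.

From there we use $v=-u\in[-u_*,1/\de]$ as a \emph{real} independent variable. With $A_0=2u+\de u^2$, equation \eqref{eqP} becomes
\[
\de\frac{dP}{dv}=\frac\lambda P-\gamma A_0,\qquad \frac{ds}{dv}=\frac1P,\qquad \frac{d\theta}{dv}=-\frac{\de u}P .
\]
Writing $P=|P|e^{i\chi}$, we get
\[
\de|P|\frac{d|P|}{dv}+i\de|P|^2\frac{d\chi}{dv}=\lambda e^{-2i\chi}-A_0|P|\,\gamma e^{-i\chi}.
\]

First let $|u|\le u_*$, and suppose that $|\lambda-\lambda_0|\le\lambda_0/10$. The region
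\[
|\chi|\le\pi/6,\qquad A_0|P|\le\tfrac32\lambda_0
\]
contains the initial point, and the solution cannot leave it. Indeed, at $|\chi|=\pi/6$ the angle $|\chi|$ decreases, because $\frac{\sqrt3}2-\frac1{10}>\frac34$. At $A_0|P|=\frac32\lambda_0$ both factors decrease, because $\frac32\cdot\frac{\sqrt3}2>\frac{11}{10}$. In this region
\[
\de\frac{d|P|}{dv}=\frac{c_1\lambda_0}{|P|}-c_2A_0,\qquad c_1(v),\,c_2(v)\in[0.4,\,1.1].
\]
It follows that $P\ne0$. Considering the values $|P|\ge\de^{-1/2}$, we also see that $\de|P|\le Cu_*^2+o(1)$. Integrating the same equation, we get
\[
\int\frac{dv}{|P|}\le Cu_*^2+o(1),
\]
where $C$ depends only on $\lambda_0$. For small $u_*$ this keeps $s$ near $t_-$, which justifies the assumption on $\lambda$. The equation also gives $\de\re P\ge cu_*^2$ at $u=-u_*$.

For $u\le-u_*$ we have $-A_0\ge|u|$. While $s$ is bounded and $\re P\ge c/\de$, this gives $\de\,d(\re P)/dv\ge|u|/2$. Hence $\de\re P\ge cu^2$, and $s$ and $\theta$ change by $O(\de)$ up to $x=0$.

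So $J_n^\tau$ is holomorphic and bounded in a fixed complex neighborhood. Assertion 1 and Vitali's theorem complete the proof. \qed

\section{Properties of the Poincar\'e map near a duck}

Fix a duck, put $\tau=t_m/2$, and choose $t_m<t_2<t_3<\min(t_1,L/2)$.

\subsection{Shape of a duck}

\begin{proposition}\label{prop-shape}
On $[\tau,t_2]$ the function $u$ converges uniformly to
\[
\bar u(s)=\operatorname{sign}(t_m-s)\sqrt{\theta_*-k(s)},
\]
and $c\le-\dot u\le C$ there. On $[t_2,\hat t\,]$ we have $u\le-c$.
\end{proposition}

\begin{proof}
By \eqref{intu}, $w\to\bar u^2$ uniformly up to the jump. Fix a small $\epsilon>0$. The sign of $\dot u$ in \eqref{sysu} gives $u\le|\bar u|+\epsilon$. It also gives $u\ge\bar u-\epsilon$ on compact subsets of $[\tau,t_m)$.

If $u\le-|\bar u|-\epsilon$ at some time $s\le t_3$, the jump follows in time $O(\de)$, which is too early. Over compact subsets of $(t_m,t_v)$, solutions cross the curve $u=\bar u+\epsilon$ only upward. So a solution above this curve cannot jump near $t_1$. These four observations prove the convergence on $[\tau,t_3]$ and the last assertion.

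Now \eqref{sysu} gives $\de P\to0$ on $[\tau,t_3]$. Since $k''<0$ there, we have $\dot\lambda=k''-\de P\in[-C,-c]$. Also $P\in[c,C]$ at $\tau$, by the Drift Lemma, and at some point $s_+\in(t_2,t_3)$, by the mean value theorem.

By \eqref{eqP}, the derivative of $P\exp(\de^{-1}\int A)$ has the sign of the decreasing function $\lambda$. Hence $P>0$ on $[\tau,s_+]$. Differentiating \eqref{eqP}, we get
\[
\de\ddot P+A\dot P=2\gamma xP^2+\dot\lambda .
\]
So $P\ge c$ at an interior minimum, and $P\le C$ at an interior maximum.
\end{proof}

In particular, $A$ has a unique zero $\bar s$ in $[\tau,\hat t\,]$, and $\bar s\to t_m$. On $[\tau,t_2]$ we have $\dot A\in[-C,-c]$, and on $[t_2,\hat t\,]$ we have $A\le-c$.

The increments relative to the duck satisfy
\begin{equation}\label{var}
\de\dot\xi=\eta-A\xi+\mathcal E,\qquad \dot\eta=-\de\xi,
\end{equation}
where $A$, $x$, $\gamma$ refer to the duck and
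\begin{equation}\label{err}
\mathcal E=-\gamma x\xi^2-\tfrac13\gamma\de\xi^3-\frac{\Delta a}T\,\Phi(x+\de\xi).
\end{equation}

\subsection{Distortion: proof of Lemma \ref{lem-dist}}

As in the Denjoy--Schwartz argument used in \cite{S}, the accumulated nonlinearity is controlled by the total size of the successive images.

\subsubsection{The expanding direction}

Let $\kappa$ solve
\[
\de\dot\kappa=-\de^2-\kappa(\kappa-A),\qquad \kappa(\tau)=A(\tau),
\]
and put $\xi_0(s)=\exp\bigl(\de^{-1}\int_\tau^s(\kappa-A)\bigr)$. Then $(\xi_0,\kappa\xi_0)$ solves \eqref{var} with $\mathcal E=0$. We claim that
\begin{equation}\label{kap}
\max(A,-\de)\le\kappa\le C\quad\text{on }[\tau,\hat t\,].
\end{equation}

The upper bound is clear. On $[\tau,t_2]$, at a point where $\kappa=A$, we have $\dot\kappa-\dot A=-\de-\dot A>0$. So $\kappa\ge A$ there, and $\kappa(\bar s)\ge0$. After $\bar s$, the inequality $A>-2\de$ holds only for a time $O(\de)$. During that time $|\dot\kappa|\le4\de$ whenever $|\kappa|\le\de$, so $\kappa$ does not reach $-\de$. Afterwards $\dot\kappa\ge0$ at $\kappa=-\de$. This proves \eqref{kap}.

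Thus $\xi_0$ is nondecreasing and $\xi_0(t_2)\ge e^{c/\de}$. By \eqref{intu}, $\Lambda_0:=\xi_0(\hat t)\le e^{C/\de}$. From $\kappa\xi_0=A(\tau)-\de\int\xi_0$ we get $\kappa(\hat t)<0$. Put, at $s=\hat t$,
\[
\Lambda=\Lambda_0\Bigl(\frac1P-\frac\kappa2\Bigr),\qquad \nu=\frac{1/P+\kappa}{1/P-\kappa/2}.
\]
Here $P\sim\frac23\de^{-3}$. Hence $c\de^3\Lambda_0\le\Lambda\le\Lambda_0$ and $|\nu|\le2$.

\subsubsection{Nonlinear terms}

For $y=\eta-\kappa\xi$, system \eqref{var} gives
\begin{equation}\label{fact}
\de\dot y=-\kappa(y+\mathcal E),\qquad \de\,\frac d{ds}\frac\xi{\xi_0}=\frac{y+\mathcal E}{\xi_0}.
\end{equation}
Since $\kappa\ge-\de$, the first equation implies
\[
|y(s)|\le|y(\tau)|\exp\Bigl(-\frac1\de\int_\tau^s\kappa\Bigr)+C\max_{[\tau,s]}|\mathcal E| .
\]
The exponential factor is bounded. Its integral over $[\tau,\hat t\,]$ is $O(\de)$, because $\kappa\ge c$ on an initial segment.

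Suppose that $|\xi|\le C_1\rho\xi_0$ up to some time. By \eqref{err}, $|\mathcal E|\le C(|\xi|^2+\de^2\rho)$ before $t_2$. After $t_2$ we have $|\mathcal E|\le C(|\xi|^2+\rho)$, while $\xi_0\ge e^{c/\de}$. Integrating the second equation of \eqref{fact}, we get
\[
\xi/\xi_0=\xi(\tau)+O\bigl(|y(\tau)|+\de\rho+C_1^2\rho^2\Lambda_0/\de\bigr).
\]
The number $\rho\Lambda_0$ is exponentially small. So for large $C_1$ the assumption persists up to $\hat t$, and
\[
\xi(\hat t)=\Lambda_0\bigl(\xi(\tau)+O(|y(\tau)|+\de\rho)\bigr),\qquad y(\hat t)=O(\rho+\rho^2\Lambda_0^2).
\]

It remains to pass from the time $\hat t$ to the section $x=0$. This transition is holomorphic and bounded in a ball of radius $\de^C$. Since $\dot\theta=1$ on $\Sigma$, it gives
\[
\Delta\hat t=\xi/P,\qquad \Delta\hat\vt=\kappa\xi+y+\xi/P,
\]
with errors $O(\de^{-C}\rho^2\Lambda^2)$. Substituting these into $\Delta\hat\sigma=\Delta a+\frac12(3\Delta\hat t-\Delta\hat\vt)$, we obtain both formulas of the lemma. \qed

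\subsection{Dips: proof of Lemma \ref{lem-dip}}

We may assume that the compact set contains $X=1$. On $[\tau,t_m+h]$ define
\begin{gather*}
E=\exp\Bigl(\frac1\de\int_{\bar s}^sA\Bigr),\qquad G=\int_\tau^sE,\qquad I=\int_\tau^s\frac GE,\\
\psi=\exp\Bigl(\frac1\de\int_\tau^s\xi\Bigr),\qquad V=E\dot\psi .
\end{gather*}
For small $h$ we have $E\ge E(\tau)$. By \eqref{var},
\begin{equation}\label{etapsi}
\eta=\de^2(X-\ln\psi).
\end{equation}
While $|\xi|\le1$, formula \eqref{err} gives $\mathcal E=-\xi^2+O(\de|\xi|^2+\de^4)$. Therefore
\begin{equation}\label{eqV}
\dot V=E\psi\bigl(X-\ln\psi+O(\de^2)\bigr)+O(|\xi V|),\qquad |V(\tau)|\le C_0\de E(\tau).
\end{equation}

\subsubsection{Gaussian integrals}

Put $r=s-\bar s$. The bounds on $\dot A$ give $e^{-Cr^2/\de}\le E\le e^{-cr^2/\de}$. They also give
\begin{equation}\label{g1}
G/E\le C\sqrt\de,\qquad I\le C\sqrt\de\qquad\text{for } r\le\sqrt\de .
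\end{equation}
For $r\ge\sqrt\de$ we have $c\sqrt\de\le G\le C\sqrt\de$, and
\begin{equation}\label{g2}
\frac{c\,\de^{3/2}}r\le EI\le C\sqrt\de\Bigl(E+\frac\de r\Bigr),\qquad 1+\ln(1+I)\le \frac{Cr^2}\de .
\end{equation}
For the lower bound, integrate only over $[s-\de/r,s]$, where $E$ varies by a bounded factor. For the upper bound, use $E(s)/E(\bar s+r')\le e^{-c(r^2-r'^2)/\de}$ for $0\le r'\le r$.

\subsubsection{Comparison with the linear equation}

Put $\epsilon=\frac12\min\re X$. Suppose that up to some time
\begin{equation}\label{boot}
|\xi|\le1,\qquad |V-XG|\le\epsilon G+2C_0\de E(\tau).
\end{equation}
Then $|\psi-1-XI|\le\epsilon I+C\de$, so
\[
c(1+I)\le\re\psi\le|\psi|\le C(1+I).
\]
Since $\xi=\de V/(E\psi)$, formulas \eqref{g1} and \eqref{g2} give $|\xi|\le C\de^{3/2}$ for $r\le\sqrt\de$, and $|\xi|\le Cr$ afterwards. So $\int|\xi|\le Ch^2+o(1)$.

Consider the function
\[
E\cdot\bigl(X(\psi-1)-\psi\ln\psi+O(\de^2)\psi\bigr).
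\]
For $r\le\sqrt\de$ it is $O(\sqrt\de\,E)$. For $r\ge\sqrt\de$, by \eqref{g2}, its modulus is at most $Cr^2\de^{-1/2}(E+\de/r)$. The integral of this last bound is $O(\de+h^2\sqrt\de)$. Integrating \eqref{eqV}, we obtain
\begin{equation}\label{Vfin}
|V-XG|\le\bigl(Ch^2+o(1)\bigr)\bigl(G+\de E(\tau)\bigr)+C_0\de E(\tau).
\end{equation}
For small $h$ and large $n$, both inequalities \eqref{boot} are thus strict. So they and \eqref{Vfin} hold on the whole segment.

\subsubsection{Return to the stable branch}

On $[t_m+h/2,\,t_m+h]$ the function $I$ is exponentially large, and Laplace's method gives $\de G/(EI)\to2|\bar u|$. By \eqref{Vfin}, up to factors $1+O(h^2)+o(1)$, we have there
\[
\psi=XI,\qquad \xi=2|\bar u|,\qquad u+\xi=|\bar u| .
\]
Hence \eqref{etapsi} becomes
\[
\eta=\de^2\bigl(X-\ln X-\ln I+O(h^2)+o(1)\bigr),\qquad\text{where }\de^2\ln I=O(\de).
\]

Let $(\theta_n^\dagger,u_n^\dagger)$ be the value at $t_m+h$ of the real solution with $X=1$ and $\xi(\tau)=\Delta a=0$. The formula for $\theta+\eta$ follows. The limit of $u_n^\dagger$ follows from assertion 1 of the Jump Lemma.

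Finally, let $z$ be the difference of the $u$-components of two of our solutions. On the same segment it satisfies $\de\dot z=-\tilde Az+O(\de^2)$ with $\re\tilde A\ge ch$. So $z(t_m+h)=O(\de^2)$. \qed

\section{The limit interval map: proof of Lemma \ref{lem-int}}

The map $S_\alpha$ is strictly convex on $(0,\infty)$, with minimum $S_\alpha(1)=\alpha$. For $0<\alpha<1$ define $z_0=1<z_1<z_2<\dots$ by $S_\alpha(z_{i+1})=z_i$. We obtain the rescaling for every sufficiently large number of iterates, so this number may be taken even. As before, a limit $c_1\alpha+c_2X^2$ with $c_1c_2\ne0$ suffices.

\subsection{The case $K>1$}

For $0\le\alpha\le1$ there is a unique fixed point $p(\alpha)>1$, and its multiplier $\lambda(\alpha)$ exceeds $1$. For $\alpha<1$ we have $z_i\to p$. The function $S_\alpha(\alpha)-p(\alpha)$ tends to $+\infty$ as $\alpha\to0$, and it is negative at $\alpha=1$. Let $\alpha_*\in(0,1)$ be a zero of it. By strict convexity,
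\[
\lambda>\frac{p-\alpha_*}{p-1},\qquad S'_{\alpha_*}(\alpha_*)<-\frac{p-\alpha_*}{1-\alpha_*}.
\]
Hence the derivative of this function at $\alpha_*$ is $S'_{\alpha_*}(\alpha_*)+\lambda/(\lambda-1)<0$.

Let $\chi_\alpha$ be the Koenigs linearizing coordinate at $p$. Put $W(\alpha,v)=\chi_\alpha(S^2_\alpha(1+v))$. Then $\partial_vW(\alpha,0)=0$ for all $\alpha$. At $(\alpha_*,0)$ we have $W=0$, $\partial_\alpha W=c_1\ne0$ and $\partial_v^2W=2c_2\ne0$.

Fix $i$ such that $z_i$ lies in the domain of $\chi_\alpha$. For large $N$ the equation $\lambda^NW(\alpha,0)=\chi_\alpha(z_i)$ has a real root $\alpha_N=\alpha_*+O(\lambda^{-N})$. Put $\Lambda=\lambda(\alpha_N)^N$. For the parameter $\alpha_N+\Lambda^{-2}\alpha$ and for $v=X/\Lambda$, Taylor's formula gives
\[
\lambda^NW-\chi(z_i)=\Lambda^{-1}\bigl(c_1\alpha+c_2X^2+o(1)\bigr).
\]
The map $S^i\circ\chi^{-1}$ sends $\chi(z_i)$ to $1$ with nonzero derivative. This proves the assertion for the iterate $S^{N+i+2}$.

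\subsection{The case $K\le1$}

For $0<\alpha\le K/2$ we have $z_{i+1}\ge z_i+\frac12$ and $z_{i+1}\ge z_i/K$. Hence
\begin{equation}\label{desc}
1\ge(S_\alpha^N)'(z_N)=\prod_{i=1}^NK\Bigl(1-\frac1{z_i}\Bigr)\ge\frac{2K^N}{(N+1)(N+2)}\ge\frac c{z_N^3}.
\end{equation}
For large $N$, the function $S_\alpha(\alpha)-z_N(\alpha)$ is negative at $\alpha=K/2$, and it tends to $+\infty$ as $\alpha\to0$. Let $\alpha_N$ be a zero of it. Then $1+N/2\le z_N\le|\ln\alpha_N|$, so $\alpha_N\to0$. By \eqref{desc}, the number $\Lambda=(S_{\alpha_N}^{N+1})'(\alpha_N)$ satisfies $|\Lambda|=\alpha_N^{-1+o(1)}$.

For the parameter $\alpha_N+\Lambda^{-2}\alpha$, compare the orbit of $1+X/\Lambda$ with the cycle $1,\alpha_N,z_N,\dots,z_0=1$. After one step the difference is
\[
\Lambda^{-2}\bigl(\alpha+\tfrac K2X^2+o(1)\bigr)=o(\alpha_N).
\]
So the second step multiplies this expression by $S'_{\alpha_N}(\alpha_N)$, changing only the term $o(1)$. The difference is then at most $\alpha_N^{1-o(1)}$.

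In the remaining $N$ steps $0<S'\le1$ at the points of the cycle, and $S''$ is bounded near them. So the nonlinear terms and the change of parameter contribute at most $N\alpha_N^{2-o(1)}=o(1/|\Lambda|)$. Therefore
\[
\Lambda\Bigl(S^{N+2}_{\alpha_N+\Lambda^{-2}\alpha}(1+X/\Lambda)-1\Bigr)\to\alpha+\tfrac K2X^2 .
\]
This proves the lemma, and with it Theorems \ref{thm-main} and \ref{thm-pre}. \qed

\end{document}
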